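\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BBG}{\mathbb G_\mu}
\newcommand{\BBK}{\mathbb K_\mu}
\newcommand{\ei}{\phi_\mu}
\newcommand{\1}{\mathbf 1}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Source terms, large data and finite energy]{Semilinear elliptic
Schr\"odinger equations with source terms: large data and everywhere singular
solutions of finite energy}
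\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^N$ ($N\ge3$) be a bounded $C^2$ domain and let
$L_\mu=\Delta+\mu\dist(\cdot,\Sigma)^{-2}$, where $\Sigma\subset\Omega$ is a
compact submanifold of codimension at least three. We consider the equation
$-L_\mu u=|u|^{p-1}u+\tau$ with boundary trace $\nu$, for measures of any size
and sign. For $p\ge\frac N{N-2}$ we prove that it has a weak solution exactly
when the equation with an absorption term and the same data has one. For all
large $p$ we construct solutions in the energy space
$H_0^1(\Omega)\cap L^{p+1}(\Omega)$. They exist for every bounded right-hand
side, and with zero data there are positive ones which are unbounded on every
open set. In particular, already for $-\Delta u=u^p$ in a ball, Pohozaev's
nonexistence theorem is false for weak solutions of finite energy, and Pacard's
partial regularity theorem is false without stationarity.

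\medskip
\noindent\textit{Key words: Hardy potentials, source terms, measure data,
Pohozaev obstruction, partial regularity, convex integration}

\medskip
\noindent\textit{Mathematics Subject Classification: 35J61, 35J10, 35D30, 35B65,
35R06}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and aim}
For elliptic equations with an absorption term, solvability with measure data
depends only on the sets that the data charge. The theory for source terms is
more restrictive. It deals with positive solutions, and these exist only for
small data. Above the Sobolev exponent there is a further restriction: in a
star-shaped domain, Pohozaev's identity rules out nontrivial smooth solutions
with zero data.

Our aim is to find out which of these restrictions hold for weak solutions. We
determine the admissible data when no smallness and no sign is imposed. We then
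show that, for large exponents, Pohozaev's obstruction disappears even in the
space on which the energy functional is defined.

\subsection{Background and main results}
We use the framework of Gkikas and Nguyen \cite{GN3}. Let $\Omega\subset\R^N$,
$N\ge3$, be a bounded $C^2$ domain and let $\Sigma\subset\Omega$ be a compact
$C^2$ submanifold without boundary, of dimension $k<N-2$. Put
\[
D=\Omega\setminus\Sigma,\quad d=\dist(\cdot,\partial\Omega),\quad
d_\Sigma=\dist(\cdot,\Sigma),\quad L_\mu=\Delta+\mu d_\Sigma^{-2},\quad
H=\tfrac{N-k-2}2 .
\]
Let $\lambda_\mu$ and $\ei$ be the first eigenvalue and a positive first
eigenfunction of $-L_\mu$. \textit{We always assume that}
\begin{equation}\label{assump}
\mu\le H^2\quad\text{and}\quad\lambda_\mu>0,
\end{equation}
and we write $\alpha_-=H-\sqrt{H^2-\mu}$. The case of the Laplacian is included
by allowing $\Sigma=\emptyset$; then $\mu=\alpha_-=0$ and $d_\Sigma\equiv1$.

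Let $g(t)=|t|^{p-1}t$ with $p>1$. Let $\tau$ be a Radon measure on $D$ with
$\int\ei\,\mathrm d|\tau|<\infty$, and let $\nu$ be a finite measure on
$\partial\Omega\cup\Sigma$. The source problem and the absorption problem are
\begin{align}
-L_\mu u&=g(u)+\tau\ \text{ in }D,\qquad \tr(u)=\nu,\label{source}\\
-L_\mu u+g(u)&=\tau\ \text{ in }D,\qquad\qquad\quad\ \tr(u)=\nu.\label{absorp}
\end{align}
Denote by $\BBG$ and $\BBK$ the Green and Martin operators of $-L_\mu$,
constructed in \cite{GN1}. Part (i) of the next definition is the integral form
of the definition in \cite{GN3}.

\begin{definition}
(i) A \textit{weak solution} of \eqref{source} is a function
$u\in L^p(\Omega;\ei)$ such that $u=\BBG[g(u)]+\BBG[\tau]+\BBK[\nu]$. For
\eqref{absorp}, $g$ is replaced by $-g$.

(ii) Let $f\in L^\infty(\Omega)$ and $X=H_0^1(\Omega)\cap L^{p+1}(\Omega)$. An
\textit{energy solution} of
\begin{equation}\label{energy}
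-L_\mu u=g(u)+f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
is a function $u\in X$ such that
\[
\int_\Omega\big(\nabla u\cdot\nabla\varphi-\mu d_\Sigma^{-2}u\varphi\big)\dx
=\int_\Omega(g(u)+f)\varphi\dx\qquad\forall\varphi\in X .
\]
\end{definition}

Thus energy solutions are the critical points of the usual $C^1$ functional on
$X$.

Positive solutions of the source problem were studied by Baras and Pierre
\cite{BP2} and by Kalton and Verbitsky \cite{KV}, and for $L_\mu$ in \cite{GN3}.
The criteria in \cite{GN3} say that a small multiple of a positive measure is
admissible if and only if the measure is bounded by a constant times a suitable
capacity. Large positive data admit no positive solution. For sign-changing
solutions and regular data, Bahri and Lions \cite{BL} obtained existence without
smallness when $\mu=0$ and $p<\frac N{N-2}$. Our first result treats the
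complementary range, with arbitrary measures.

\begin{theorem}\label{th1}
Let $p\ge\frac N{N-2}$. Then the following statements are equivalent.

1. Problem \eqref{source} has a weak solution.

2. Problem \eqref{absorp} has a weak solution.

3. $\BBG[\tau]+\BBK[\nu]=u_*+\BBG[F]$ for some $u_*\in L^p(\Omega;\ei)$ and
$F\in L^1(\Omega;\ei)$.

4. The weak solutions of \eqref{source} form a dense subset of
$L^1(\Omega;\ei)$.
\end{theorem}

Statement 3 is linear in $(\tau,\nu)$, so the size of the data plays no role. It
is the analogue of the condition of Gallou\"et and Morel \cite{GM} for
absorption terms. Through statement 2, every criterion for \eqref{absorp} becomes
a criterion for \eqref{source}. For example, let $\Sigma=\emptyset$. By
\cite{BP1}, a finite measure $\tau$ is admissible with $\nu=0$ if and only if
$|\tau|$ vanishes on sets of zero $C_{2,p'}$-capacity. By \cite{MV}, a measure
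$\nu$ is admissible with $\tau=0$ if and only if $|\nu|$ vanishes on subsets of
$\partial\Omega$ of zero $C_{2/p,p'}$-capacity. For $\mu\neq0$ see \cite{GN2}.

The solutions given by Theorem \ref{th1} need not have finite energy. The same
is true of the singular solutions of $-\Delta u=u^p$ constructed by Pacard
\cite{P1}, Mazzeo and Pacard \cite{MP} and Chen and Lin \cite{CL}. It is also
true of the solutions with boundary singularities of del Pino, Musso and Pacard
\cite{DMP}, recently extended to all subcritical exponents for which they can
exist by Song and Zou \cite{SZ} (see also \cite{AKW}).

The energy space appeared to be much more rigid. Let $\mu=0$ and $f=0$. If
$p\le\frac{N+2}{N-2}$, energy solutions are smooth \cite{BK}. If
$p>\frac{N+2}{N-2}$, Pacard \cite{P2} proved that a positive solution of finite
energy which is also \textit{stationary}, that is, critical under deformations
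of the domain variable, is smooth outside a closed set of dimension at most
$N-2\frac{p+1}{p-1}$. Stationarity is also the property behind the identity of
Pohozaev \cite{Po}. To our knowledge it was not known, for any $N$ and any
supercritical $p$, whether these two results hold for all energy solutions. Our
main theorems show that they do not.

\begin{theorem}\label{th2}
There exists $p_0=p_0(N)$ such that the following holds for all $p\ge p_0$. For
every $f\in L^\infty(\Omega)$, the energy solutions of \eqref{energy} form a
dense subset of $L^1(\Omega)$. If $f=0$, so do the energy solutions with compact
support in $D$.
\end{theorem}

\begin{theorem}\label{th3}
Let $p\ge p_0(N)$ and $(p-1)\alpha_-<2$. Then problem \eqref{energy} with $f=0$
has infinitely many positive energy solutions which are essentially unbounded on
every nonempty open subset of $\Omega$.
\end{theorem}

The condition $(p-1)\alpha_-<2$ is automatic for $\mu\le0$. For $\mu>0$ it is the
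known restriction on the existence of positive solutions; see \cite{Fall,GN3}.
If $\Omega$ is a ball and $\mu=0$, Theorem \ref{th3} gives positive solutions of
$-\Delta u=u^p$ in $H_0^1(\Omega)\cap L^{p+1}(\Omega)$ whose singular set is the
whole ball. In particular they are not radial. This is the counterpart, for a
scalar equation, of Rivi\`ere's everywhere discontinuous harmonic maps \cite{Ri}.

The last theorem shows that positive measure data are exactly what can be left
behind by a sequence of such solutions.

\begin{theorem}\label{th4}
Let $\Sigma=\emptyset$ and $p\ge p_0(N)$. The closure in $L^1(\Omega)$ of the set
of positive energy solutions of \eqref{energy} with $f=0$ is the set of all
nonnegative $U\in L^p_{loc}(\Omega)$ such that $-\Delta U\ge U^p$ in the sense of
distributions.
\end{theorem}

These functions $U$ are the nonnegative weak solutions of \eqref{source} with
$\tau\ge0$ and $\nu\ge0$. We point out two limitations. The number $p_0$ is not
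computed, and we do not know whether Theorems \ref{th2}--\ref{th4} hold for all
$p>\frac{N+2}{N-2}$. Also, none of our theorems asserts the existence of regular
solutions.

The proofs use an iteration of the kind introduced by Nash \cite{Nash}, with
concentrated perturbations as in \cite{BV,MS}. The defect of an approximate
solution is gathered into small peaks, where part of it is taken up by the source
term. For Theorem \ref{th1}, radial peaks suffice. To keep the energy finite, the
defect must decrease faster than the height of the peaks increases. We achieve
this by concentrating it on thin rings of codimension two. Their cross-section is
the Liouville bubble, which describes the planar Lane--Emden equation for large
$p$ \cite{RW,AG}. Each ring is adjusted to the value of the current approximation
at its centre. One step then multiplies the defect by $C/p$ and the height by a
bounded factor. The strategy of inserting localized singular structures with
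summable energies goes back to \cite{Ri}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:pre} contains the
linear facts that we need and a lemma on absorption terms. Theorem \ref{th1} is
proved in Section \ref{sec:weak}. Theorems \ref{th2}--\ref{th4} are proved in
Section \ref{sec:energy}, which is independent of Section \ref{sec:weak}.
Appendix \ref{app} contains an estimate for the potential of a ring.

\subsection{Notations}

$\bullet$ $m=\frac2{p-1}$. The equation $-\Delta u=g(u)$ is invariant under
$u\mapsto r^mu(r\,\cdot)$.

$\bullet$ $\sigma=|\mathbb S^{N-1}|$ and
$\Gamma(x)=\frac{|x|^{2-N}}{(N-2)\sigma}$. We use Newton's theorem: if $q\ge0$ is
radial, then $\Gamma*q\le(\int q)\Gamma$, with equality outside any centred ball
containing $\supp q$.

$\bullet$ $\CA$ is the class of $C^1$ functions with locally bounded Laplacian.

$\bullet$ $\|\cdot\|$ is the norm of $L^1(\Omega;\ei)=L^1(\Omega,\ei\dx)$.

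$\bullet$ $a\approx b$ means $C^{-1}b\le a\le Cb$, and $\1_A$ is the indicator
function of $A$.

\section{Preliminaries}\label{sec:pre}

\subsection{The linear equation}
The following facts are due to \cite{DD,GN1} and are collected in
\cite[Sections 2 and 4]{GN3}. For every $\mu\le H^2$ we have
$\lambda_\mu>-\infty$ and
\begin{equation}\label{eigen}
\ei\approx d\,d_\Sigma^{-\alpha_-},\qquad
\ei\in H^1_0(\Omega)\ \text{ if }\mu<H^2 .
\end{equation}
Under \eqref{assump}, $\ei=\lambda_\mu\BBG[\ei]$. If $F\in L^1(\Omega;\ei)$, then
$v=\BBG[F]$ solves $-L_\mu v=F$ in $\mathcal D'(D)$ and
\begin{equation}\label{kato}
\lambda_\mu\|v\|\le\|F\|,\qquad
\lambda_\mu\int_\Omega v^+\ei\dx\le\int_{\{v>0\}}F\ei\dx .
\end{equation}
The Green kernel is the increasing limit of the Green kernels of an exhaustion of
$D$. Hence an $L_\mu$-harmonic function whose modulus is bounded by a Green
potential is zero. It follows that
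\begin{equation}\label{repr}
|v|\le C\ei,\quad -L_\mu v=F\in L^1(\Omega;\ei)\quad\Longrightarrow\quad
v=\BBG[F].
\end{equation}
Finally, since $N-k\ge3$, Hardy's inequality
$\int d_\Sigma^{-2}\varphi^2\le C\int|\nabla\varphi|^2$ holds in $H_0^1(\Omega)$
and $C_c^\infty(D)$ is dense in $X$. So a function $u\in X$ is an energy solution
as soon as it satisfies the equation in $\mathcal D'(D)$.

\subsection{Absorption terms}
The next lemma follows the method of Brezis and Strauss \cite{BS}.

\begin{lemma}\label{lem:abs}
Let $u_*\in L^p(\Omega;\ei)$ and $\beta(x,t)=g(u_*(x)+t)-g(u_*(x))$. For every
$F\in L^1(\Omega;\ei)$ there exists $v\in L^p(\Omega;\ei)$ such that
$v=\BBG[F-\beta(\cdot,v)]$.
\end{lemma}

\begin{proof}
Assume first that $|F|\le C\ei$, and put
$\beta_n=\max\{-n\ei,\min\{\beta,n\ei\}\}$. The map
$v\mapsto\BBG[F-\beta_n(\cdot,v)]$ is continuous on $L^1(\Omega;\ei)$. Its range
is dominated by $C_n\ei$ and is bounded in $C^1_{loc}(D)$, hence is relatively
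compact. By Schauder's theorem it has a fixed point $v_n$. Applying \eqref{kato}
to $\pm v_n$ and to $\pm v_n-\BBG[|F|]$, we get
\[
\|\beta_n(\cdot,v_n)\|\le\|F\|,\qquad |v_n|\le\BBG[|F|]\le C\ei .
\]
In particular $|\beta_n(\cdot,v_n)|\le C(|u_*|^p+\ei^p)\in L^1_{loc}(D)$. Thus a
subsequence of $v_n$ converges a.e.\ to a distributional solution $v$ of
$-L_\mu v=F-\beta(\cdot,v)$. By Fatou's lemma
$\beta(\cdot,v)\in L^1(\Omega;\ei)$, and \eqref{repr} gives the integral
equation.

If $v,\tilde v$ correspond to $F,\tilde F$, then \eqref{kato} yields
$\|\beta(\cdot,v)-\beta(\cdot,\tilde v)\|\le\|F-\tilde F\|$. The general case
follows by density.
\end{proof}

\section{Weak solutions with large data}\label{sec:weak}
In this section $p\ge\frac N{N-2}$, and constants may depend on $N$ and $p$.

\subsection{Radial peaks}

\begin{lemma}\label{lem:rad}
There are $c_0,\kappa_0\in(0,1)$ with the following property. For every
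$\kappa\in(0,\kappa_0)$ there exist nonnegative functions $v\in\CA$ and
$q\in L^\infty$, supported in $\overline B_1$, such that
\[
-\Delta v=q-\frac{\kappa}{|B_1|}\1_{B_1},\quad \int q=\kappa,\quad v^p\le q,\quad
\int v^p\ge c_0\kappa,\quad\int v\le C\kappa .
\]
\end{lemma}

\begin{proof}
For $s\in(0,1)$ put
\[
I(s)=\int_{B_1}(|x|+s)^{(2-N)p}\dx,\qquad
q=\frac{\kappa}{I(s)}(|x|+s)^{(2-N)p}\1_{B_1},
\]
and $v=\Gamma*(q-\kappa|B_1|^{-1}\1_{B_1})$. Let $M(r)=\int_{B_r}q$. Since $q$ is
radially nonincreasing, $M(r)\ge\kappa r^N$ for $r\le1$. Hence $v=0$ outside
$B_1$ and
\[
v(r)=\frac1\sigma\int_r^1\big(M(t)-\kappa t^N\big)t^{1-N}\,\mathrm dt\ge0
\qquad(r\le1).
\]
We have $q\le C\kappa s^{-N}$. Together with Newton's theorem this gives
$v\le\Gamma*q\le C_1\kappa(|x|+s)^{2-N}$, and so $\int v\le C\kappa$.

Since $p\ge\frac N{N-2}$, $I(s)\to\infty$ as $s\to0$. For small $\kappa$ we can
therefore choose $s$ with $C_1^p\kappa^{p-1}I(s)=1$, and $s\to0$ as $\kappa\to0$.
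With this choice $v^p\le q$.

Take $\kappa_0$ so small that $s\le\frac18$ and $M(\frac18)\ge\frac34\kappa$. The
set $\{|x|\le\frac18,\ M(|x|)\ge\kappa/4\}$ carries at least half of the mass of
$q$. On this set, integrating only over $r+s\le t\le2(r+s)\le\frac12$, we find
$v\ge c\kappa(r+s)^{2-N}$, that is, $v^p\ge c'q$. This proves the lower bound.
\end{proof}

\begin{lemma}\label{lem:step1}
Let $u\in L^p(\Omega;\ei)$, $E\in L^1(\Omega;\ei)$ and $\eta>0$. There exists
$v\in\CA$ with compact support in $D$ such that $\|v\|\le\eta$,
$\||v|^p\|\le2\|E\|$ and
\[
\|E-L_\mu v-g(u+v)+g(u)\|\le\big(1-\tfrac{c_0}2\big)\|E\| .
\]
\end{lemma}

\begin{proof}
We may assume $E\ne0$. Fix $\tilde E\in C_c(D)$ with
$\|E-\tilde E\|\le\frac{c_0}8\|E\|$. By Vitali's covering theorem, for each $n$
there are finitely many disjoint balls $B^i=B_{r_i}(x_i)$, with $r_i\le1/n$ and
contained in a fixed compact subset of $D$, such that
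$E_n=\sum_i\tilde E(x_i)\1_{B^i}$ tends to $\tilde E$ in $L^1$. We discard the
balls with $\tilde E(x_i)=0$.

For large $n$, let $w_i$ be the function $v$ of Lemma \ref{lem:rad} for
$\kappa=|B_1||\tilde E(x_i)|r_i^{m+2}$, and put
\[
v_n=\sum_i\operatorname{sign}\tilde E(x_i)\,r_i^{-m}
w_i\Big(\frac{\cdot-x_i}{r_i}\Big).
\]
On each ball,
\[
\int_{B^i}|E_n-\Delta v_n-g(v_n)|\le(1-c_0)\int_{B^i}|E_n|,\qquad
\int_{B^i}|v_n|^p\le\int_{B^i}|E_n|,
\]
and $\int_{B^i}|v_n|\le Cn^{-2}\int_{B^i}|E_n|$. Since $\ei$ is positive and
continuous in $D$, these inequalities hold with the weight $\ei$ up to a factor
$1+o(1)$.

Thus $v_n$ is bounded in $L^p$ and tends to $0$ in $L^1$. Hence
$d_\Sigma^{-2}v_n\to0$ in $L^1$. By the lemma of Brezis and Lieb \cite{BrL}, also
$g(u+v_n)-g(u)-g(v_n)\to0$ in $L^1$. It suffices to take $v=v_n$ with $n$ large.
\end{proof}

\subsection{Characterization of admissible data}

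\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
Statement 4 implies statement 1. Each of statements 1 and 2 implies statement 3,
with $u_*=u$ and $F=\mp g(u)$. If statement 3 holds, apply Lemma \ref{lem:abs}
with the datum $F-g(u_*)$. Then $u_*+v$ solves \eqref{absorp}.

It remains to show that statement 3 implies statement 4. Let
$\varphi\in C_c^\infty(D)$ and $\eta>0$. Put $u_0=u_*+\varphi$ and
$E_0=-F-L_\mu\varphi-g(u_0)$. By \eqref{repr}, the identity
\begin{equation}\label{approx}
u_j=\BBG[g(u_j)+E_j]+\BBG[\tau]+\BBK[\nu]
\end{equation}
holds for $j=0$. Given $(u_j,E_j)$, take $v_j$ from Lemma \ref{lem:step1} with
$\|v_j\|\le2^{-j-1}\eta$, and set
\[
u_{j+1}=u_j+v_j,\qquad E_{j+1}=E_j-L_\mu v_j-g(u_{j+1})+g(u_j).
\]
By \eqref{repr}, identity \eqref{approx} is preserved. The quantities $\|E_j\|$
and $\||v_j|^p\|$ decay geometrically, so $u_j$ converges in $L^p(\Omega;\ei)$ to
some $u$. By \eqref{kato} we can pass to the limit in \eqref{approx}. Thus $u$ is
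a weak solution and $\|u-u_0\|\le\eta$. The functions $u_*+\varphi$ are dense in
$L^1(\Omega;\ei)$, and the proof is complete.
\end{proof}

\section{Solutions of finite energy}\label{sec:energy}
In this section $p\ge p_0(N)$, and $p_0$ is increased finitely many times.
\textit{In Subsections \ref{sub:ring} and \ref{sub:cube}, the constants $C,c$ and
the implicit constants depend only on $N$.} Constants which also depend on $p$
are denoted by $C_p$. Put
\[
\theta=\frac{N-2-2m}{N-2-m},\quad\gamma=N(1-\theta),\qquad
R=2^{-\lfloor p\rfloor},\quad h=R^2,\quad R'=R-\sqrt N\,h .
\]
We may assume $m<\frac12$, $\theta>\frac12$ and $\gamma<1$. Two facts are used
repeatedly. First, $R$ is smaller than any fixed power of $1/p$. Second,
$\gamma\le C/p$, so exponentially large quantities become bounded when raised to
the power $\gamma$. In particular $h^{-\gamma}\le C$.

\subsection{Rings}\label{sub:ring}
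Write $x=(x',x_N)\in\R^{N-1}\times\R$. Let $\CS=\{|x'|=1,\ x_N=0\}$, a sphere of
codimension two, and let $\delta=\dist(\cdot,\CS)$. For $0<\rho\le\frac14$ put
\begin{equation}\label{defF}
W_\rho=-2\ln\Big(1+\frac{\delta^2}{\rho^2}\Big),\qquad
F_\rho=\frac8{\rho^2}e^{W_\rho}\1_{\{\delta<1/2\}},\qquad Z_\rho=\Gamma*F_\rho .
\end{equation}
The mass $\int F_\rho$ is continuous in $\rho$, and $\int F_\rho\approx1$. By
Lemma \ref{lem:app} there is a continuous function $\rho\mapsto z_\rho$, with
$|z_\rho|\le C$, such that
\begin{equation}\label{Zest}
\begin{aligned}
|Z_\rho-(z_\rho-4\ln\rho+W_\rho)|&\le C\delta^{1/2}&&\text{if }\delta\le\tfrac14,\\
0\le Z_\rho&\le C(1+|x|)^{2-N}&&\text{if }\delta\ge\tfrac14 .
\end{aligned}
\end{equation}

The next lemma moves a mass $\kappa$, spread uniformly over $B_{R'}$, onto the
ring $s\CS$. There it matches the source term up to a relative error $C/p$. The
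small positive term $\zeta$ is kept in reserve in order to control signs.

\begin{lemma}\label{lem:ring}
Let $0<\kappa\le h^N$ and $|u_*|\le\frac14$. There exist positive numbers
$s,\rho,t$ and functions $v\in\CA$, $q\ge0$, $\xi$ such that, with $\ell=|x|+s$
and
\[
\zeta=\kappa\big(\ell^{1-N}+p^{-3}s\,\ell^{-N-1}\big)\1_{B_{R'}},\qquad
P=\frac{s^{-m-2}}{p^2}\,\frac{\rho}{(\rho+\delta(x/s))^{3}},
\]
the following statements hold.

(i) $s\le h/8$, $s^{N-2-m}\approx p\kappa$, $e^{-p/2}\le\rho\le e^{-p/8}$, and
\[
(1-p^{-2})\kappa\le t|B_R|\le(1-\sigma R)\kappa .
\]

(ii) $\supp v\subset\overline B_{R'}$, $\supp q\subset B_{2s}$,
$\int q\le\kappa$, and
\[
-\Delta v=q+\zeta+\xi-t\1_{B_{R'}},\qquad|\xi|\le CR\,\zeta .
\]

(iii) $|v|\le Cp\kappa\,\ell^{2-N}$ and $v\ge-CR$.

(iv) Let $x\in B_{R'}$ and let $b$ be a real number with $|b|\le\frac13$. If
$|x|\le2s$, assume also that $|b-u_*|\le p^{-4}$. Then, at the point $x$,
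\begin{equation}\label{match}
-\tfrac14\zeta\le q-g(b+v)+g(b)\le\tfrac14\zeta+CP\1_{B_{2s}} .
\end{equation}
Moreover, $b+v(x)\ge\frac12$ if $\delta(x/s)\le\rho$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Choice of the parameters. Put $\kappa'=(1-p^{-2})\kappa$. For
$\rho\in[e^{-p/2},e^{-p/8}]$ define $A$ and $s$ by
\begin{equation}\label{As}
pA^{p-1}\rho^2=8,\qquad s^{N-2-m}\,\frac Ap\int F_\rho=\kappa' .
\end{equation}
Then $1\le A\le3$ and $s^{N-2-m}\approx p\kappa$. Since $p\kappa\le ph^N$, this
gives $s\le h/8$. The function
\[
\rho\longmapsto\frac{s^mu_*}A+\frac{z_\rho-4\ln\rho}p
\]
is continuous. It is at most $\frac34+\frac Cp$ at $\rho=e^{-p/8}$, and at least
$\frac74-\frac Cp$ at $\rho=e^{-p/2}$. Hence we can fix $\rho$ such that
\begin{equation}\label{tune}
s^mu_*+\frac Ap(z_\rho-4\ln\rho)=A(1-p^{-2}).
\end{equation}

\noindent\textbf{Step 2:} Construction of $v$. Set
\[
q=\frac Ap\,s^{-m-2}F_\rho(x/s),\qquad v_0=\Gamma*q=\frac Ap\,s^{-m}Z_\rho(x/s).
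\]
Then $\int q=\kappa'$. Define $t$ by $t|B_{R'}|=\kappa'+\int\zeta$. As
$\int\zeta\le Cp^{-3}\kappa$ and $|B_{R'}|\ge(1-CR)|B_R|$, statement (i) holds.

Let $\chi\in C_c^\infty(B_{R'})$ satisfy $0\le\chi\le1$, $\chi=1$ on $B_{R/2}$ and
$|\nabla^j\chi|\le CR^{-j}$ for $j=1,2$. Put
\[
v=v_0+\Gamma*(\zeta-t\1_{B_{R'}})-(1-\chi)(v_0-\kappa'\Gamma),\qquad
\xi=\Delta\big[(1-\chi)(v_0-\kappa'\Gamma)\big].
\]
By Newton's theorem $v=0$ outside $B_{R'}$. Since $q$ is even and supported in
$B_{2s}$,
\[
|\nabla^j(v_0-\kappa'\Gamma)|\le C\kappa s^2|x|^{-N-j}\quad
\text{for }|x|\ge R/2,\ j=0,1 .
\]
The function $v_0-\kappa'\Gamma$ is harmonic there, and $s\le R^2$. So $\xi$ is
supported in $B_{R'}\setminus B_{R/2}$ and
$|\xi|\le C\kappa R^{2-N}\le CR\,\zeta$. This proves (ii).

We have $0\le\Gamma*\zeta\le Cp^{-3}\kappa\,\ell^{2-N}$. For $|x|\ge s$ this is
Newton's theorem, and for $|x|\le s$ it follows from the value at the origin.
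Therefore, in $B_{R'}$,
\begin{equation}\label{vv0}
-C\kappa R^{2-N}\le v-v_0\le C\kappa R^{2-N}+Cp^{-3}\kappa\,\ell^{2-N}.
\end{equation}
Note that $\kappa R^{2-N}\le R$, $s^{-m}/p\approx\kappa s^{2-N}$ and
$\ln(1/\rho)\le p/2$. Hence \eqref{Zest} and \eqref{vv0} give (iii). They also
give
\begin{equation}\label{vfar}
|v|\le C\,\frac{\ln p}p\,s^{-m}(\ell/s)^{2-N}\qquad
\text{if }\delta(x/s)\ge p^{-5}.
\end{equation}

\noindent\textbf{Step 3:} Proof of (iv). Write $W=W_\rho(x/s)$. Since
$(1+W_\rho^2)F_\rho\le C\rho(\rho+\delta)^{-3}$, we have
\begin{equation}\label{qP}
\frac{1+W^2}p\,q\le CP\1_{B_{2s}},\qquad
\zeta\ge c\,p^{-4}s^{-m-2}(\ell/s)^{-N-1}\ \text{ in }B_{R'} .
\end{equation}

\noindent\textbf{Case 1:} $\delta(x/s)\ge p^{-5}$. Then $W^2\ge p$, so
$0\le q\le CP\1_{B_{2s}}$. By \eqref{vfar},
$|v|\le\frac14s^{-m}(\ell/s)^{2-N}$. Using $mp=m+2$, we obtain
\begin{align*}
|g(b+v)-g(b)|&\le p(2|b|)^{p-1}|v|+p(2|v|)^{p-1}|v|\\
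&\le|v|+p\,2^{-p}s^{-m-2}(\ell/s)^{(2-N)p}.
\end{align*}
By (iii), $|v|\le CpR\,\zeta$. By \eqref{qP}, the last term is at most $\zeta/8$.
This proves \eqref{match}.

\noindent\textbf{Case 2:} $\delta(x/s)<p^{-5}$. By \eqref{Zest}, \eqref{tune} and
\eqref{vv0},
\begin{equation}\label{core}
s^m(b+v)=A\Big(1+\frac{W-\eta}p\Big),\qquad
\eta=\frac1p+O(p^{-5/2})\in\Big[0,\frac2p\Big].
\end{equation}
By \eqref{As}, $q=s^{-m-2}A^pe^W$. We use the elementary inequalities
\[
0\le e^y-(1+y/p)_+^p\le y^2e^y/p\qquad(y\le0)
\]
with $y=W-\eta$. They give
\[
0\le q-(b+v)_+^p\le C\,\frac{1+W^2}p\,q\le CP\1_{B_{2s}} .
\]
By (iii), $b+v\ge-\frac12$. Hence $g(b+v)-g(b)$ differs from $(b+v)_+^p$ by at
most $2^{1-p}$, which is at most $\zeta/4$ by \eqref{qP}. This proves
\eqref{match}. Finally, if $\delta(x/s)\le\rho$, then $W\ge-2\ln2$ and
\eqref{core} gives $b+v\ge\frac12$.
\end{proof}

\subsection{Reduction of the defect in a cube}\label{sub:cube}
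Let $Q$ be a cube of side $r$, let $u\in\CA$ near $Q$, and let
$V,f,E\in L^\infty(Q)$ satisfy
\begin{equation}\label{defect}
-\Delta u=Vu+g(u)+f+E\quad\text{in }Q.
\end{equation}
The functions $V$ and $f$ are fixed, and $E$ is called the \textit{defect} of
$u$. We say that $Q$ is \textit{admissible} for $u$ if
\[
r^m|u|\le\tfrac14,\qquad r^2|V|\le1,\qquad r^{m+2}(|f|+|E|)\le1
\qquad\text{a.e. in }Q.
\]
We put $\mm(Q,E)=|Q|\,\|E\|_{L^\infty(Q)}$. The quantity $\mm(Q,E)^\theta$ scales
like the energy.

\begin{proposition}\label{prop:cube}
Let $Q$ be admissible for $u$. There exist $v\in\CA$, with compact support in the
interior of $Q$, and a partition of $Q$ into finitely many cubes $Q'$ of side at
most $r/2$, with the following properties. Each $Q'$ is admissible for $u'=u+v$.
The defect $E'$ of $u'$ satisfies
\begin{equation}\label{gain}
\sum_{Q'}\mm(Q',E')^\theta\le\tfrac12\,\mm(Q,E)^\theta,
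\end{equation}
and
\begin{equation}\label{cost}
\int_Q\big(|\nabla v|^2+|v|^{p+1}\big)\le C_p\,\mm(Q,E)^\theta,\qquad
\int_Q|v|\le C_p\,r^2\,\mm(Q,E).
\end{equation}
If $u\ge0$, $f\ge0$ and $E>0$ a.e.\ in $Q$, then $u'\ge0$ and $E'>0$ a.e.\ in
$Q$, and $u'\ge\frac12r^{-m}$ on one of the cubes $Q'$.
\end{proposition}

\begin{proof}
Under the scaling $u\mapsto r^mu(r\,\cdot)$, the quantity $\mm$ is divided by
$r^{N-2-m}$. The first integral in \eqref{cost} is divided by
$r^{N-2-2m}=r^{(N-2-m)\theta}$, and the second by $r^{N-m}$. So we may assume
$r=1$. Put $\eps=\|E\|_{L^\infty(Q)}\le1$. Since $|u|\le\frac14$ and
$|\Delta u|\le2$,
\begin{equation}\label{grad}
|\nabla u(x)|\le C/R\qquad\text{if }\dist(x,\partial Q)\ge R .
\end{equation}

\noindent\textbf{Step 1:} Definition of $v$. Divide $Q$ into cells $Q_i$ of side
$h$ and centre $x_i$. Call a cell \textit{inner} if
$\dist(x_i,\partial Q)\ge3R$. Let $Q^\circ$ be the union of the inner cells, so
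that $|Q\setminus Q^\circ|\le CR$. Put $E^\circ=E\1_{Q^\circ}$ and
$\kappa_i=\int_{Q_i}E^\circ$. Then $|\kappa_i|\le\eps h^N$.

We first spread out the defect. Let
\[
\psi=\frac{\1_{B_R}}{|B_R|},\qquad\omega=|x|^{1-N}\1_{B_R},\qquad
J=\Gamma-\Gamma*\big(\omega+(1-\sigma R)\psi\big).
\]
Since $\omega+(1-\sigma R)\psi$ is a radial probability density, $J$ vanishes
outside $B_R$ and $0\le J\le CR\,\omega$. The function $w=-J*E^\circ$ belongs to
$\CA$ and satisfies
\begin{equation}\label{w}
-\Delta w=-E^\circ+\omega*E^\circ+(1-\sigma R)\,\psi*E^\circ,\quad
|w|\le CR\,\omega*|E^\circ|\le C\eps R^2 .
\end{equation}

Next we insert one ring in each cell with $\kappa_i\ne0$. Apply Lemma
\ref{lem:ring} with $\kappa=|\kappa_i|$ and
$u_*=u(x_i)\operatorname{sign}\kappa_i$. Translate $v,q,\zeta,\xi,P,\ell$ to the
point $x_i$, and multiply $v,q,\zeta,\xi,t$ by $\operatorname{sign}\kappa_i$.
Denote the resulting objects by
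$v_i,q_i,\zeta_i,\xi_i,t_i,P_i,\ell_i,s_i,\rho_i$. If $\kappa_i=0$, put $s_i=h$
and $\ell_i=|x-x_i|+h$, and let $v_i,q_i,\zeta_i,\xi_i,t_i,P_i$ be zero. Define
\[
v=w+\sum_iv_i .
\]
This function has compact support in the interior of $Q$.

If $\kappa_i\neq0$, then $s_i^{-m}|\kappa_i|\le C_p|\kappa_i|^\theta$ and
$s_i^{N-2-2m}\le C_p|\kappa_i|^\theta$. So Lemma \ref{lem:ring} (ii) and (iii)
give
\[
\int|\nabla v_i|^2\le\sup|v_i|\int|\Delta v_i|\le C_p\eps^\theta,\quad
\int|v_i|^{p+1}\le C_p\eps^\theta,\quad\int|v_i|\le C_p\eps .
\]
Moreover $|w|+|\nabla w|\le C\eps$, and the number of cells depends only on $N$
and $p$. This proves \eqref{cost}.

\smallskip
\noindent\textbf{Step 2:} The new defect. Fix a cell $Q_i$, and in it write
$u'=b+v_i$ with $b=u+w+\sum_{j\ne i}v_j$. If $x\in Q_i$ and $j\ne i$, then
$|x-x_j|\ge h/2$. Comparing sums with integrals, we find in $Q_i$
\begin{equation}\label{others}
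|b-u|\le Cp\,\eps R^2,\qquad\sum_{j\ne i}|\zeta_j|\le C\eps\,(R+p^{-3}).
\end{equation}
Hence $|b|\le\frac13$. If $\kappa_i\neq0$, then \eqref{grad} also gives
$|b-u(x_i)|\le CR\le p^{-4}$ in $B_{2s_i}(x_i)$. Since $g$ is odd, Lemma
\ref{lem:ring} (iv) applies at every point of $Q_i$, for either sign of
$\kappa_i$.

We have $E'=E-\Delta v-Vv-g(u+v)+g(u)$. Since $q_j$ is supported in $Q_j$, in
$Q_i$ this reads
\begin{equation}\label{Eprime}
E'=E_1+\omega*E^\circ+\sum_j(\zeta_j+\xi_j)+\big[q_i-g(b+v_i)+g(b)\big]-E_2,
\end{equation}
where
\[
E_1=E-E^\circ+\sum_jT_j,\qquad E_2=g(b)-g(u)+Vv,
\]
\[
T_j(x)=(1-\sigma R)\int_{Q_j}E^\circ(y)\psi(x-y)\,\mathrm dy
-t_j\1_{B_{R'}(x_j)}(x).
\]
As $|g'|\le1$ on $[-\frac13,\frac13]$,
\begin{equation}\label{E2}
|E_2|\le2|w|+2\sum_j|v_j|\le CR\,\omega*|E^\circ|+CpR\sum_j|\zeta_j| .
\end{equation}

If $|x-x_j|<R'$, then $T_j(x)=(1-\sigma R)\kappa_j/|B_R|-t_j$. By Lemma
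\ref{lem:ring} (i), this number has the sign of $\kappa_j$, or is zero, and its
modulus is at most $p^{-2}\eps h^N/|B_R|$. For a given $x$ there are at most
$C(R/h)^N$ such indices $j$. The other nonzero terms have
$R'\le|x-x_j|\le R+\sqrt N\,h$. There are at most $CR\,(R/h)^N$ of them, and each
is bounded by $\eps h^N/|B_R|$. Hence $|\sum_jT_j|\le C\eps p^{-2}$. Moreover,
all $T_j$ are nonnegative if $E\ge0$.

Combining these bounds with \eqref{match} and \eqref{w}--\eqref{E2}, we obtain
\begin{equation}\label{major}
|E'|\le\eps\1_{Q\setminus Q^\circ}+C\eps p^{-2}+C|\zeta_i|
+CP_i\1_{B_{2s_i}(x_i)}\qquad\text{in }Q_i .
\end{equation}

\noindent\textbf{Step 3:} The partition. By Lemma \ref{lem:ring} and
\eqref{major}, in $Q_i$ we have
\[
|u'|\le C\ell_i^{-m},\qquad|E'|\le Ce^p\ell_i^{-m-2}.
\]
Let $\Lambda\ge e$. Subdivide $Q_i$ dyadically, and stop at a cube $Q'$ as soon
as its side $r'$ satisfies $r'\le\Lambda^{-p}\min_{Q'}\ell_i$. This gives a
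finite partition. Since $\ell_i$ is $1$-Lipschitz,
\begin{equation}\label{whit}
\tfrac14\Lambda^{-p}\ell_i\le r'\le\Lambda^{-p}\ell_i\qquad\text{in }Q'.
\end{equation}
As $mp\ge2$, we get $(r')^m|u'|\le C\Lambda^{-2}$ and
$(r')^{m+2}|E'|\le Ce^{-p}$ in $Q'$. We fix $\Lambda=\Lambda(N)$ so large that
$C\Lambda^{-2}\le\frac14$. Then every $Q'$ is admissible.

\smallskip
\noindent\textbf{Step 4:} Proof of \eqref{gain}. Let $\Phi\ge0$ satisfy
$\sup_{Q'}\Phi\le C\inf_{Q'}\Phi$. By \eqref{whit} and $\Lambda^{p\gamma}\le C$,
\begin{equation}\label{sumint}
\big(|Q'|\sup_{Q'}\Phi\big)^\theta\le C(r')^{-\gamma}\int_{Q'}\Phi^\theta
\le C\int_{Q'}\Phi^\theta\ell_i^{-\gamma}.
\end{equation}
This applies to the first three terms in \eqref{major}. If $\kappa_i\ne0$, a cube
$Q'$ which meets $B_{2s_i}(x_i)$ has diameter at most
$3\sqrt N e^{-p}s_i\le\rho_is_i$. So it lies in $B_{3s_i}(x_i)$, and
\eqref{sumint} applies to $P_i$ on it. Using $\gamma=N(1-\theta)$, we compute
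\begin{align*}
\int_{Q_i}\ell_i^{-\gamma}&\le Ch^{N-\gamma}\le Ch^N,\\
\int_{Q_i}|\zeta_i|^\theta\ell_i^{-\gamma}
&\le|\kappa_i|^\theta\int_{Q_i}\big(\ell_i^{\theta-N}
+p^{-3\theta}s_i^\theta\ell_i^{-N-\theta}\big)
\le Cp^{-3\theta}|\kappa_i|^\theta,\\
\int_{B_{3s_i}(x_i)}P_i^\theta\ell_i^{-\gamma}
&\le C\Big(\int_{B_{3s_i}(x_i)}P_i\Big)^\theta
\le C\big(p^{-2}s_i^{N-2-m}\big)^\theta\le Cp^{-\theta}|\kappa_i|^\theta .
\end{align*}
In the last line we used H\"older's inequality and
$\int_{B_3}\rho(\rho+\delta)^{-3}\le C$. Finally,
$\sum_i|\kappa_i|^\theta\le\eps^\theta h^{-\gamma}\le C\eps^\theta$. Since
$t\mapsto t^\theta$ is subadditive, we conclude that
\[
\sum_{Q'}\mm(Q',E')^\theta\le C\big(R+p^{-2\theta}+p^{-\theta}\big)\eps^\theta .
\]
The constant depends only on $N$, so \eqref{gain} holds for large $p$.

\smallskip
\noindent\textbf{Step 5:} Positivity. Let $u\ge0$, $f\ge0$ and $E>0$ a.e. By
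\eqref{match}, \eqref{Eprime} and \eqref{E2},
\[
E'\ge E-E^\circ+(1-CR)\,\omega*E^\circ+\big(\tfrac34-CpR\big)\sum_j\zeta_j>0
\quad\text{a.e. in }Q.
\]
By Lemma \ref{lem:ring} (iii), $u'\ge-\frac12$. Also $u'=u\ge0$ near
$\partial Q$. Testing the equation of $u'$ with its negative part $u'_-$ gives
$\int|\nabla u'_-|^2\le2\int(u'_-)^2$. The first Dirichlet eigenvalue of $Q$ is
$N\pi^2>2$, hence $u'\ge0$. Every inner cell has $\kappa_i>0$. On a cube $Q'$
which meets the ring $x_i+s_i\CS$ we have $u'\ge\frac12$, by Lemma
\ref{lem:ring} (iv). The proof is complete.
\end{proof}

\subsection{Proof of the main results}
Constants may now depend on all the data.

\begin{proposition}\label{prop:iter}
Let $p\ge p_0$ and $f\in L^\infty(\Omega)$. Let $u_0\in X$ be of class $\CA$ in
$D$, and put $E_0=-L_\mu u_0-g(u_0)-f$. Assume that
\begin{equation}\label{start}
|u_0|\le Cd_\Sigma^{-m},\qquad|E_0|\le Cd_\Sigma^{-m-2}\qquad\text{in }D.
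\end{equation}
Then for every $\eta>0$ there is an energy solution $u$ of \eqref{energy} with
$\|u-u_0\|_{L^1(\Omega)}\le\eta$. Moreover:

(i) if $u_0$ and $E_0$ have compact support in $D$, so does $u$;

(ii) if $u_0\ge0$, $f\ge0$ and $E_0>0$ a.e., then $u>0$ a.e.\ and $u$ is
essentially unbounded on every nonempty open subset of $\Omega$.
\end{proposition}

\begin{proof}
Put $V=\mu d_\Sigma^{-2}$ and $d_D=\dist(\cdot,\partial D)$. Take a Whitney
decomposition of $D$, and divide each of its cubes into $n^N$ congruent cubes.
Call the resulting partition $\CP_0$. By \eqref{start}, all its cubes are
admissible for $u_0$ if $n$ is large. Since $\gamma<1$ and
$(m+2)\theta+\gamma=2+2m<3\le N-k$,
\begin{gather*}
S:=\sum_{Q\in\CP_0}\mm(Q,E_0)^\theta
\le C_n\int_Dd_\Sigma^{-(m+2)\theta}d_D^{-\gamma}\dx<\infty,\\
\sum_{Q\in\CP_0}\mm(Q,E_0)\le C\int_Dd_\Sigma^{-m-2}\dx\le C,
\end{gather*}
where the last constant does not depend on $n$.

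Given $(u_j,E_j,\CP_j)$, apply Proposition \ref{prop:cube} in each cube of
$\CP_j$. This gives $(u_{j+1},E_{j+1},\CP_{j+1})$. Each partition is locally
finite in $D$, and the perturbations made at one step have disjoint supports. By
\eqref{gain} and \eqref{cost},
\[
\int_\Omega\big(|\nabla(u_{j+1}-u_j)|^2+|u_{j+1}-u_j|^{p+1}\big)\le C_p2^{-j}S .
\]
Hence $u_j$ converges in $X$ to some $u$. As $\theta<1$, \eqref{gain} also
implies $\sum_{Q'}\mm(Q',E')\le\frac12\mm(Q,E)$. Therefore
\[
\|E_j\|_{L^1(\Omega)}\le C2^{-j},\qquad
\|u_{j+1}-u_j\|_{L^1(\Omega)}\le Cn^{-2}2^{-j}.
\]
Passing to the limit in \eqref{defect}, we see that $u$ is an energy solution.
Also $\|u-u_0\|_{L^1}\le\eta$ if $n$ is large. A cube on which the defect
vanishes is never modified, which proves (i).

Under the assumptions of (ii), $u_j\ge0$ and $E_j>0$ a.e.\ for all $j$. So
$u\ge0$. Suppose that $u\le M$ a.e.\ in a nonempty open set $O$. For all large
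$j$, the set $O$ contains a cube $Q\in\CP_j$, of side $r\le C2^{-j}$. There is a
cube $Q'\in\CP_{j+1}$ inside $Q$ on which $u_{j+1}\ge\frac12r^{-m}$. The later
perturbations vanish near $\partial Q'$, so $u-u_{j+1}\in H_0^1(Q')$. Taking
traces on $\partial Q'$, we get $M\ge\frac12r^{-m}$. This is impossible for large
$j$. In particular $u\not\equiv0$, and the strong maximum principle in the
connected set $D$ gives $u>0$ a.e.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Every $u_0\in C_c^\infty(D)$ satisfies \eqref{start}, and these functions are
dense in $L^1(\Omega)$. If $f=0$, then $E_0$ has compact support in $D$. The
result follows from Proposition \ref{prop:iter}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
Assume first $\Sigma\ne\emptyset$. We have $\alpha_-<m<\frac12\le H$, so
$\mu<H^2$. The function $\mu\mapsto\lambda_\mu$ is concave and finite, hence
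continuous for $\mu<H^2$. So we can choose $\mu'\in(\mu,H^2)$ with
$\lambda_{\mu'}>0$ and $H-\sqrt{H^2-\mu'}<m$. By \eqref{eigen},
$\phi_{\mu'}\in H_0^1(\Omega)$ and $\phi_{\mu'}\le Cd_\Sigma^{-m}$. In particular
$\phi_{\mu'}\in X$ and $\phi_{\mu'}^{p-1}\le Cd_\Sigma^{-2}$.

For $u_0=t\phi_{\mu'}$ we have
\[
E_0=u_0\big(\lambda_{\mu'}+(\mu'-\mu)d_\Sigma^{-2}-t^{p-1}\phi_{\mu'}^{p-1}\big).
\]
This is positive for small $t>0$, and \eqref{start} holds. If
$\Sigma=\emptyset$, the same is true for $u_0=t\phi_0$. Proposition
\ref{prop:iter} (ii) gives solutions with the stated properties arbitrarily close
to each of these functions $u_0$. Hence there are infinitely many.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th4}}]
By Fatou's lemma, every $L^1$ limit of positive solutions is a nonnegative
supersolution.

Conversely, let $U\ge0$ satisfy $-\Delta U\ge U^p$. The case $U\equiv0$ is
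covered by the previous proof, so assume $U\not\equiv0$. Since $\Omega$ is of
class $C^2$, the Riesz decomposition gives $U\in L^1(\Omega)$,
$U^p\in L^1(\Omega;d)$ and $U=\mathbb G_0[U^p]+U_1$, where $U_1\ge0$ is
superharmonic.

Let $(S_t)$ be the Dirichlet heat semigroup of $\Omega$. The function $S_tU$ is
positive and belongs to $H_0^1(\Omega)$. It is bounded, has bounded Laplacian,
and tends to $U$ in $L^1(\Omega)$ as $t\to0$. Since $S_tU_1$ is superharmonic,
Jensen's inequality gives
\[
-\Delta S_tU\ge S_t(U^p)\ge(S_tU)^p .
\]
Hence, for $0<t<1$, the function $u_0=(1-t)S_tU$ has a bounded and strictly
positive defect. We conclude by Proposition \ref{prop:iter} (ii).
\end{proof}

\appendix
\section{The potential of a ring}\label{app}

\begin{lemma}\label{lem:app}
Let $Z_\rho$ be defined by \eqref{defF}, with $0<\rho\le\frac14$. There is a
continuous function $\rho\mapsto z_\rho$, with $|z_\rho|\le C$, such that
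\eqref{Zest} holds. The constants depend only on $N$.
\end{lemma}

\begin{proof}
Put $y=(|x'|-1,x_N)\in\R^2$, so that $\delta=|y|$. On functions of $y$,
\[
\Delta=\Delta_y+\frac{N-2}{|x'|}\,\partial_{y_1},\qquad\text{and}\qquad
2\Delta_y\ln(\rho^2+|y|^2)=\frac{8\rho^2}{(\rho^2+|y|^2)^2}.
\]
Let $\chi$ be a smooth function of $\delta$ which equals $1$ for
$\delta\le\frac14$ and $0$ for $\delta\ge\frac12$. Put
\[
Y=-2\chi\ln(\rho^2+\delta^2),\qquad\Psi=F_\rho+\Delta Y .
\]
Then $Z_\rho=Y+\Gamma*\Psi$, and $|\Psi|\le C\delta^{-1}\1_{\{\delta<1/2\}}$
uniformly in $\rho$. Since $\CS$ has codimension two,
$\int_{B_r(x)}|\Psi|\le Cr^{N-1}$ for every ball $B_r(x)$. Splitting the
convolution into dyadic annuli, we obtain
\[
|\Gamma*\Psi(x)|\le C(1+|x|)^{2-N},\qquad
|\Gamma*\Psi(x)-\Gamma*\Psi(\tilde x)|\le C|x-\tilde x|^{1/2}.
\]
By rotational symmetry, $\Gamma*\Psi$ takes a constant value $z_\rho$ on $\CS$.
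This value equals $Z_\rho|_{\CS}+4\ln\rho$, so it is continuous in $\rho$. Since
$Y=-4\ln\rho+W_\rho$ for $\delta\le\frac14$, estimate \eqref{Zest} follows.
\end{proof}

\end{document}
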